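\documentclass[12pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Pj}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The Second Main Theorem for Lie systems]{The Second Main Theorem with truncation level one holds for solutions of Lie systems}
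\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Griffiths and Vojta conjectured a Second Main Theorem for entire curves in
arbitrary projective manifolds. We prove it, with truncation level one and a
uniform exceptional set, for curves that are algebraic over a solution of a
linear differential equation, or more generally of a Lie system, with small
coefficients. The manifold and the simple normal crossing divisor are
arbitrary. For an unrestricted entire curve, the conjectured inequality holds
up to a constant multiple of the number of distinct zeros of its Wronskian.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Noguchi's inequality and the problem considered here}
Let $X$ be a complex projective manifold of dimension $n$, and let $D$ be a
reduced divisor on $X$ with simple normal crossings, possibly empty. For a
holomorphic curve $f\colon\C\to X$, let $T_f(r,L)$ be the characteristic
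function for a line bundle $L$, and let $T_f(r)$ be the one for a fixed ample
bundle $A$. The function $N^{[1]}(r,f^*D)$ counts the points of $f^{-1}(D)$
without multiplicity. The symbol $\parallel$ indicates that a set of radii of
finite measure is excluded. Constants implied by $O(\cdot)$ may depend on the
curve. We use the standard results of Nevanlinna theory as given in
\cite{NW2014}.

The central open problem of the subject is due to Griffiths
\cite{Griffiths1972} and, in the following form, to Vojta \cite{Vojta1998}.

\begin{conjecture}\label{conj}
For every $\varepsilon>0$ there is a proper Zariski closed subset
$Z\subset X$ such that every entire curve $f$ with $f(\C)\not\subset Z$ satisfies
\begin{equation}\label{eq:conj}
 T_f(r,K_X+D)\le N^{[1]}(r,f^*D)+\varepsilon T_f(r)+O(\log r)\qquad\parallel .
\end{equation}
\end{conjecture}

For $K_X+D$ big, this contains the Green--Griffiths conjecture
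\cite{GreenGriffiths1980} on the algebraic degeneracy of entire curves and its
logarithmic version.

Noguchi \cite{Noguchi2011} proved an inequality of this shape, truncated at
level $n$, from a smooth connection on $T_X$. The components of $D$ must be
totally geodesic, and the covariant Wronskian of $f$ must be nonzero with
subharmonic logarithmic modulus. He asked for further examples. Wang and Xie
\cite{WangXie2026} showed that a connection with this subharmonicity on all
disks exists only if $X$ has a holomorphic projective connection. Among
manifolds of general type, that leaves the ball quotients. A hypothesis of this
kind on the manifold is thus too restrictive, and one is led to place the
hypothesis on the curve.

\begin{question}\label{question}
Which entire curves satisfy \eqref{eq:conj} on an arbitrary pair $(X,D)$?
\end{question}

The main known answer concerns curves in commutative algebraic groups. It is
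due to Yamanoi for abelian varieties \cite{Yamanoi2004} and to Noguchi,
Winkelmann and Yamanoi for semi-abelian varieties \cite{NWY2008}. Finite covers
are treated in \cite{NWY2007,Yamanoi2015}, and maps from $\C^p$ in
\cite{ZWang2026}. Guo and Wang \cite{GuoWang} and Ru and Wang \cite{RuWang}
allow curves that are highly ramified over a toric boundary. Function field
counterparts are found in \cite{CZ2008,Gao2026}. In all these works the curve is
governed by invariant differential forms. A different line of research treats
all curves, but only for generic hypersurfaces and without the sharp
coefficient in \eqref{eq:conj}; see \cite{HVX2019} and, for hyperbolicity,
\cite{GHX2026}.

Here we remove the commutativity. The resulting class includes the curves
defined by linear differential equations, such as those built from Airy or
Bessel functions.

\subsection{Basic definitions}
Let $Y$ be a projective manifold with a fixed ample bundle, and let
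$\xi_1,\dots,\xi_s$ be holomorphic vector fields on $Y$. They need not commute.

\begin{definition}\label{def:lie}
A holomorphic curve $h\colon\C\to Y$ \emph{solves the Lie system} with
meromorphic coefficients $a=(a_1,\dots,a_s)$ if
\begin{equation}\label{eq:lie}
 h'(z)=\sum_{i=1}^s a_i(z)\,\xi_i(h(z))
\end{equation}
away from the poles of $a$. We put $T(r,a)\coloneqq\sum_iT(r,a_i)$.

Let $\Gamma\subset X\times Y$ be a locally closed algebraic subset whose
projection to $Y$ has finite fibers. A triple $(f,h,a)$ is \emph{admissible} if
$f\colon\C\to X$ is holomorphic, \eqref{eq:lie} holds, and
$(f(z),h(z))\in\Gamma$ outside a discrete set.
\end{definition}

A linear system $U'=M(z)U$ gives a Lie system on projective space. A curve in a
semi-abelian variety solves one on a smooth equivariant compactification. The
set $\Gamma$ allows $f$ to be an algebraic function of $h$.

Fix also a rational map $p\colon X\dashrightarrow\Pj^N$ that is generically
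finite onto its image, for example an embedding. Let $f$ be a curve not
contained in the indeterminacy locus of $p$. Take a reduced representation of
$p\circ f$, and let $W_f$ be the ordinary Wronskian of a basis of the linear
span of its components. The zeros of $W_f$ do not depend on these choices. We
call them the \emph{inflection points} of $f$ and count them, without
multiplicity, by $N^{[1]}(r,W_f)$. For a map $f$ from a compact Riemann surface
the same definition applies locally, and $\iota(f)$ denotes the number of
distinct inflection points.

A meromorphic function $u$ is \emph{small} if
$T(r,u)=o(T_f(r))+O(\log r)\ \parallel$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Fix $X,D,Y,\xi_1,\dots,\xi_s,\Gamma$ and $\varepsilon>0$. There are a proper
Zariski closed subset $Z\subset X$ and a constant $C$ such that every admissible
triple with $f(\C)\not\subset Z$ satisfies
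\[
 T_f(r,K_X+D)\le N^{[1]}(r,f^*D)+\varepsilon T_h(r)+C\,T(r,a)+O(\log r)
 \qquad\parallel .
\]
\end{theorem}

Neither $Z$ nor $C$ depends on the coefficients $a$. The first consequence
answers Question~\ref{question} for linear differential equations.

\begin{theorem}\label{thm:linear}
Fix $X,D,p$, an integer $e\ge1$ and $\varepsilon>0$. There is a proper Zariski
closed subset $Z\subset X$ such that \eqref{eq:conj} holds for every entire
curve $f$, with $f(\C)\not\subset Z$, of one of the following types.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $p\circ f$ has a reduced representation by entire functions, each
satisfying a nonzero linear differential equation of order at most $e$ with
polynomial coefficients.
\item $p\circ f=[1:u_1:\dots:u_N]$, and each $u_j$ satisfies a monic linear
differential equation of order at most $e$ with small coefficients.
\item $p\circ f=[1:g_1\circ\phi_1:\dots:g_N\circ\phi_N]$, where the $g_j$ are
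transcendental entire solutions of equations as in \textup{(a)} and the $\phi_j$
are arbitrary entire functions.
\end{enumerate}
\end{theorem}

Type (c) with $g_j=\exp$ describes all curves in an algebraic torus. To our
knowledge the statement is new already for the Airy function.

The second consequence applies to every entire curve. It uses no connection on
$X$.

\begin{theorem}\label{thm:wronskian}
Fix $X,D,p$ and $\varepsilon>0$. There are a proper Zariski closed subset
$Z\subset X$ and a constant $C$ such that every entire curve $f$ with
$f(\C)\not\subset Z$ satisfies
\[
 T_f(r,K_X+D)\le N^{[1]}(r,f^*D)+\varepsilon T_f(r)+C\,N^{[1]}(r,W_f)+O(\log r)
 \qquad\parallel .
\]
Moreover, every map $f\colon B\to X$ from a compact Riemann surface of genus $g$,
with $f(B)\not\subset Z$, satisfies
\[
 \deg f^*(K_X+D)\le \#f^{-1}(D)+\varepsilon\deg f^*A+C\,(\iota(f)+g+1).
\]
\end{theorem}

\begin{theorem}\label{thm:general-type}
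Suppose that $K_X+D$ is big and $n\ge2$. There are a proper Zariski closed subset
$Z\subset X$ and a constant $C$, depending on $X,D,p$, such that curves not
contained in $Z$ satisfy, respectively,
\begin{align*}
 T_f(r)&\le C\bigl(N^{[1]}(r,f^*D)+N^{[1]}(r,W_f)\bigr)+O(\log r)\quad\parallel,\\
 \deg f^*A&\le C\bigl(\#f^{-1}(D)+\iota(f)+g+1\bigr).
\end{align*}
No entire curve in $X\setminus D$ of one of the types in
Theorem~\ref{thm:linear} is Zariski dense.
\end{theorem}

These results do not settle Conjecture~\ref{conj} or the Green--Griffiths
conjecture. When the number of inflection points is comparable to $T_f(r)$,
Theorem~\ref{thm:wronskian} may give no information.

The proof of Theorem~\ref{thm:main} runs as follows. Noetherian induction
reduces the theorem to one generic solution. Its Zariski closure over the field
of coefficients carries a regular flow, but no group is given on it. We show that
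it nevertheless has enough vector fields, and that they can be taken tangent to
a prescribed invariant subscheme. One blow-up divides the relevant divisors into
an invariant part and a part transverse to the flow. Contracting logarithmic
forms with the vector fields gives a rational section of $-(K_X+D)$ without poles
on the invariant part. The curve meets the transverse part almost always simply,
and this yields truncation level one.

Several ingredients have predecessors. Straightening a flow by a fundamental
solution is classical in the theories of Kolchin \cite{Kolchin1973} and Buium
\cite{Buium1986}. For linear equations, Andr\'e \cite{Andre2014} showed that
solution algebras correspond to quasi-homogeneous varieties. The dimension
count in Lemma~\ref{lem:codim} adapts Yamanoi's argument \cite{Yamanoi2004}.
Multiple zeros are removed by differentiation as in
\cite{Yamanoi2004,NWY2008,CZ2008}.

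Section~\ref{sec:prelim} contains the reduction to a generic solution. The
vector fields are constructed in Section~\ref{sec:fields}, the transverse part
is estimated in Section~\ref{sec:transverse}, and Theorem~\ref{thm:main} is proved
in Section~\ref{sec:proof}. Section~\ref{sec:consequences} derives the other
theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Facts from differential algebra}
All fields have characteristic zero. We use three classical facts.

\begin{enumerate}[label=\textup{(D\arabic*)}]
\item\label{D1} In a ring of differential polynomials over $\C$ in finitely many
variables, radical differential ideals satisfy the ascending chain condition,
and each is a finite intersection of prime differential ideals
(Ritt--Raudenbush; see \cite[Chapter~VII]{Kaplansky}).
\item\label{D2} If $K\subset\widetilde K$ are differential fields, then $K$ and
the constants of $\widetilde K$ are linearly disjoint over the constants of $K$.
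If $k$ has field of constants $\CC$ and $R$ is a $\CC$-algebra with the zero
derivation, then every differential ideal of $R\otimes_\CC k$ is generated by
elements of $R$. Both statements follow by differentiating a relation of
minimal length; see \cite{Kolchin1973,Buium1986}.
\item\label{D3} A derivation of a Noetherian domain containing $\mathbb Q$
preserves its integral closure \cite{Seidenberg1966}.
\end{enumerate}

A derivation of the function field of a variety $V$ is \emph{regular on $V$} if it
preserves $\OO_V$. It need not vanish on the ground field.

\begin{lemma}\label{lem:blowup}
Let $\theta$ be regular on $V$ and preserve a nonzero coherent ideal $\JJ$. Then
$\theta$ is regular on the normalized blow-up of $\JJ$ and preserves the inverse
image of $\JJ$.
\end{lemma}

\begin{proof}
For local sections $u,t$ of $\JJ$ we have
$\theta(u/t)=\theta u/t-(u/t)(\theta t/t)$. So $\theta$ preserves the ring
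$\OO_V[\JJ/t]$, and $\theta t/t$ belongs to this ring. Now apply \ref{D3}.
\end{proof}

\subsection{Reduction to a generic solution}\label{sec:reduction}
Fix $\varepsilon$. Call a set of admissible triples \emph{good} if one pair $(Z,C)$
satisfies the conclusion of Theorem~\ref{thm:main} for all its members. A finite
union of good sets is good.

Write $\Gamma$ as a finite union of affine varieties, each contained in a product
of affine open subsets of $X$ and $Y$. Outside a discrete set, the curve $(f,h)$
stays in a piece that contains the generic point of its Zariski closure. We may
therefore assume that $\Gamma$ is one such piece. Let $\mathcal A$ be the ring of
differential polynomials in the affine coordinates of $\Gamma$ and in
$a_1,\dots,a_s$. Each triple defines a differential homomorphism $\varphi$ from
$\mathcal A$ to the field of meromorphic functions.

Suppose that the theorem is false. By \ref{D1}, there is a radical differential
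ideal $\mathfrak p$ that is maximal with the property that the triples
annihilating it do not form a good set. By \ref{D1} again, $\mathfrak p$ is prime.
From now on we consider only these triples. For $P\notin\mathfrak p$, those with
$\varphi(P)=0$ form a good set. In particular, some triple has $\varphi(P)\ne0$.

Let $L$ be the fraction field of $\mathcal A/\mathfrak p$, with derivation
$\delta$. By the last remark, every equation satisfied by all the triples holds
in $L$. We obtain a point $(x,y)\in\Gamma(L)$ such that
\begin{equation}\label{eq:generic}
 \delta\bigl(u(y)\bigr)=\sum_i a_i\,(\xi_iu)(y)
\end{equation}
for each function $u$ regular near $y$. The point $x$ is generic in $X$ over $\C$.
Otherwise all the curves $f$ would lie in one proper closed subset, and our set of
triples would be good.

Let $\CC$ be the field of constants of $L$. Put
\[
 k\coloneqq\CC(\delta^ja_i:\ 1\le i\le s,\ j\ge0),\qquad K\coloneqq k(y).
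\]
These are differential subfields of $L$, both with field of constants $\CC$.
Since $\Gamma$ has finite fibers over $Y$, the field $K(x)$ is finite over $K$. It
is therefore stable under $\delta$, and $L=K(x)$.

A statement holds for \emph{general triples} if, for some $P\notin\mathfrak p$, it
holds whenever $\varphi(P)\neq0$. Given finitely many nonzero elements of $L$, the
map $\varphi$ of a general triple is defined and nonzero on them and commutes with
differentiation. We use only finitely many elements of $L$, so we identify them
with meromorphic functions. Elements of $\CC$ become complex numbers.

Write $S(r)$ for any quantity satisfying
\[
 |S(r)|\le C\,T(r,a)+O(\log^+T_h(r)+\log r)\qquad\parallel,
\]
with $C$ \emph{independent of the triple}. An element $u\in k$ is a fixed rational
expression in constants and in derivatives of the $a_i$. Hence
\begin{equation}\label{eq:sizes}
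 T(r,u)=S(r)\quad(u\in k),\qquad T(r,u)\le c_uT_h(r)+S(r)\quad(u\in K),
\end{equation}
where $c_u$ is independent of the triple. To reach a contradiction, it suffices to
prove, for each $\eta>0$ and general triples, that
\begin{equation}\label{eq:goal}
 T_f(r,K_X+D)\le N^{[1]}(r,f^*D)+\eta T_h(r)+S(r).
\end{equation}
Indeed, for $\eta=\varepsilon/2$ this exhibits our set of triples as a union of two
good sets.

\subsection{Weil functions}\label{sec:weil}
Each $z\in\C$ gives a \emph{finite place}, with $\log|u|_z\coloneqq-\ord_zu$, and an
\emph{infinite place}, with absolute value $|u(z)|$. For a function $\lambda$ on
places, let $m(r,\lambda)$ be the mean of its infinite part over $|z|=r$, and put
\[
 N(r,\lambda)\coloneqq\int_1^r\sum_{|z|<t}\lambda_z\,\frac{dt}t,\qquad
 T(r,\lambda)\coloneqq m(r,\lambda)+N(r,\lambda).
\]
Jensen's formula says that $T(r,\log|u|)=O(1)$ for $u\not\equiv0$.

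An \emph{error function} has the form $\gamma_v=c\sum_{u\in\Phi}\log^+|u|_v$, with $c$
added at the infinite places. Here the constant $c\geq0$ and the finite set
$\Phi\subset k$ are independent of the triple. By \eqref{eq:sizes}, both
$m(r,\gamma)$ and $N(r,\gamma)$ are $S(r)$. The letter $\gamma$ denotes an error
function that may change from line to line.

Let $V$ be an integral projective $k$-variety with $k(V)\subset L$, and let
$\II\ne0$ be a coherent ideal. Choose a line bundle $\LL$, nonzero sections $s_i$
generating $\LL$, and nonzero sections $t_j$ generating $\II\otimes\LL$. Ratios of
sections lie in $L$, so we may set
\[
 \lambda_v(\II)\coloneqq\log\frac{\max_i|s_i|_v}{\max_j|t_j|_v}.
\]
At finite places this is an integer. For a proper closed subset $W$ with radical
ideal $\II_W$, we write $\lambda(W)\coloneqq\lambda(\II_W)$.

\begin{lemma}\label{lem:weil}
\begin{enumerate}[label=\textup{(\roman*)}]
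\item If a section $t$ lies in the subsheaf generated by sections $t_j$, then
$\log|t|\le\max_j\log|t_j|+\gamma$.
\item If $\II\subset\JJ$, then $\lambda(\JJ)\le\lambda(\II)+\gamma$. In particular
$\lambda(\II)\ge-\gamma$.
\item Up to an error function, $\lambda(\II)$ is independent of the choices,
additive for products of ideals, and unchanged by dominant pull-back.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $V$ in a projective space with coordinates $x_i$. On the affine chart
$x_i\ne0$ we have $t=\sum_jP_{ij}(x/x_i)\,t_j$, with polynomials $P_{ij}$ over $k$. At a
given place, use a chart for which $|x_i|_v$ is maximal. This proves (i), with $\Phi$
the set of coefficients of the $P_{ij}$. If $(s_i',t_j')$ are chosen for
$\JJ\supset\II$, each $s'_it_j$ lies in the subsheaf generated by the products
$s_lt'_m$. This gives (ii) and the independence. The rest follows by multiplying or
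pulling back the chosen sections.
\end{proof}

\section{The absence of new constants forces enough vector fields}\label{sec:fields}

Let $V_0\subset Y_k$ be the Zariski closure of $y$. It is an integral projective
$k$-variety with function field $K$. Consider the derivation of $\OO_{Y_k}$ that acts
as $\delta$ on $k$ and as $\sum a_i\xi_i$ on $\OO_Y$. By \eqref{eq:generic}, it
preserves the ideal of $V_0$ and induces $\delta$ on $K$. Thus $\delta$ is regular on
$V_0$.

\begin{proposition}\label{prop:fields}
Let $\JJ\subset\OO_{V_0}$ be a coherent ideal preserved by $\delta$. Let $\mathfrak g$ be
the space of $k$-linear derivations that are regular on $V_0$ and preserve $\JJ$.
Then $\mathfrak g$ spans $\Der_k(K)$ over $K$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: Straightening the flow.}
The group $G\coloneqq\operatorname{Aut}^0(Y)$ is a connected algebraic group whose Lie
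algebra is identified with $H^0(Y,T_Y)$ \cite{MO1967}. Let $\xi_i^R$ be the
right-invariant vector field on $G$ corresponding to $\xi_i$. Let $\tilde k$ be the
function field of $G_k$, and extend $\delta$ to $\tilde k$ by letting it act as
$\sum a_i\xi_i^R$ on $\OO_G$. Denote the constants of $\tilde k$ by $\tilde\CC$.

The automorphism $(g,w)\mapsto(g,gw)$ of $G\times Y$ carries $(\xi_i^R,0)$ to
$(\xi_i^R,\xi_i)$. So there is an automorphism of $Y_{\tilde k}$ that transforms the
derivation $\delta+\sum a_i\xi_i$ into the one acting only on $\tilde k$. The ideal of
$\widetilde V\coloneqq V_0\times_k\tilde k$ is preserved by this derivation, and so is
the extension $\widetilde\JJ$ of $\JJ$. By \ref{D2} we obtain a second product
decomposition
\begin{equation}\label{eq:two-products}
 \widetilde V=V_0\times_k\tilde k\simeq V^\flat\times_{\tilde\CC}\tilde k ,
\end{equation}
in which the functions on $V^\flat$ are constants for $\delta$ and $\widetilde\JJ$ is
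extended from $V^\flat$. Since $G$ is geometrically integral, $\widetilde V$ is
integral. Let $\widetilde K$ be its function field.

\medskip
\noindent\textbf{Step 2: Comparing the two products.}
Let $\theta$ be a derivation of $\tilde k$ that vanishes on $k$ and on $\tilde\CC$. By
\eqref{eq:two-products}, it has an extension $\theta_1$ to $\widetilde K$ that vanishes
on $K$, and an extension $\theta_2$ that vanishes on $\tilde\CC(V^\flat)$. Both are
regular on $\widetilde V$ and preserve $\widetilde\JJ$. Their difference is
$\tilde k$-linear. As $\mathfrak g$ is the space of sections of a coherent sheaf whose
formation commutes with field extension,
\[
 \theta_2-\theta_1\in\mathfrak g\otimes_k\tilde k .
\]

\medskip
\noindent\textbf{Step 3: These vector fields span.}
Let $\omega\in\Omega_{K/k}$ be annihilated by $\mathfrak g$. Since $\theta_1$ vanishes on
$K$, the form $\omega$ is annihilated by every $\theta_2$. Let $K_0\subset\widetilde K$ be
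the field generated by $k$ and $\tilde\CC(V^\flat)$. A derivation of $\widetilde K$ over
$K_0$ is determined by its restriction to $\tilde k$, and $\tilde k$ is finitely
generated over $k$. Hence the $\theta_2$ span $\Der_{K_0}(\widetilde K)$, and $\omega$
maps to zero in $\Omega_{\widetilde K/K_0}$.

On the other hand, the constants of $K$ lie in $k$, and $K_0$ is generated over $k$ by
constants. By \ref{D2}, the fields $K$ and $K_0$ are linearly disjoint over $k$. A
transcendence basis of $K$ over $k$ is therefore algebraically independent over $K_0$.
So $\Omega_{K/k}\to\Omega_{\widetilde K/K_0}$ is injective, and $\omega=0$.
\end{proof}

\section{Transverse subvarieties are met almost simply}\label{sec:transverse}

In this section $V$ is any integral projective model of $K$ over $k$ on which $\delta$ is
regular, and $d\coloneqq\dim V$. For a nonzero coherent ideal $\II$, let $\II'$ be the
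ideal generated by $\II$ and $\delta\II$. Let $\II^{(j)}$ be the $j$-th iterate of this
operation. We call $\II$ \emph{transverse} if $\II^{(j)}=\OO_V$ for some $j$. An ideal
containing a transverse ideal is transverse. All estimates below are for general
triples.

\begin{lemma}\label{lem:derivative}
We have $\lambda_z(\II)\le\lambda_z(\II')+1+\gamma_z$ at every finite place, and
\[
 m(r,\lambda(\II))\le m(r,\lambda(\II'))+S(r).
\]
\end{lemma}

\begin{proof}
Take $\LL$, $s_i$, $t_j$ as in Section~\ref{sec:weil}, and put $u_{ij}\coloneqq t_j/s_i$.
In a local frame, the section $w_{ij}\coloneqq s_i^2\,\delta u_{ij}$ of $\LL^2$ equals
$s_i\delta t_j-t_j\delta s_i$. It is therefore regular, and the $s_it_j$ and $w_{ij}$
together generate $\II'\otimes\LL^2$. Since $w_{ij}=s_it_j\cdot\delta u_{ij}/u_{ij}$,
\[
 \lambda(\II)\le\lambda(\II')+\max_{i,j}\log^+\Bigl|\frac{\delta u_{ij}}{u_{ij}}\Bigr|+\gamma .
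\]
A logarithmic derivative has only simple poles, which gives the first assertion. The
second follows from the lemma on the logarithmic derivative and \eqref{eq:sizes}.
\end{proof}

\begin{lemma}\label{lem:codim}
Suppose that the zero set of $\II$ has codimension at least two. Then, for every
$\eta>0$,
\[
 N\bigl(r,\min(1,\lambda(\II)^+)\bigr)\le\eta T_h(r)+S(r).
\]
\end{lemma}

\begin{proof}
Choose $\LL$ very ample, with the $s_i$ the coordinates of an embedding. Let $\JJ_M$ be
the sheaf of functions $u$ such that $\delta^ju\in\II$ for all $j<M$, with
$\JJ_0=\OO_V$. By the Leibniz rule, $\JJ_M$ is an ideal, and $u\mapsto\delta^ju$ is an
$\OO_V$-linear map $\JJ_j\to\OO_V/\II$ with kernel $\JJ_{j+1}$. Consequently
\[
 h^0\bigl(V,(\OO_V/\JJ_M)\otimes\LL^m\bigr)\le M\,h^0\bigl(V,(\OO_V/\II)\otimes\LL^m\bigr)
 \le c\,Mm^{d-2},
\]
while $h^0(V,\LL^m)$ grows like $m^d$. Fix a positive integer $q$, take $m$ large, and put
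$M\coloneqq qm$. Then $\JJ_M\otimes\LL^m$ has a nonzero section $t$. Set
$\mu\coloneqq\log(\max_i|s_i|^m/|t|)$, so that $\mu\ge-\gamma$.

On the affine chart $s_i\ne0$, write each $\delta^j(t/s_i^m)$, $j<M$, as a combination of
the generators $t_l/s_i$ of $\II$. The multipliers are polynomials over $k$ in the ratios
$s_\nu/s_i$. Let $z$ be a point where none of the finitely many coefficients of these
polynomials has a pole, and suppose that $\lambda_z(\II)\ge1$. Choose $i$ with $|s_i|_z$
maximal. Then the meromorphic function $t/s_i^m$ and its first $M-1$ derivatives vanish
at $z$, so $\mu_z\ge M$. The excluded points are absorbed by an error function, and we
get
\[
 M\min(1,\lambda_z(\II)^+)\le\mu_z+\gamma_z
\]
at every finite place. By Jensen's formula and \eqref{eq:sizes},
\[
 N(r,\mu)\le T(r,\mu)+S(r)\le m\,c_0T_h(r)+S(r),
\]
where $c_0$ depends only on the $s_i$. Divide by $M$ and take $q\ge c_0/\eta$.
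\end{proof}

\begin{proposition}\label{prop:transverse}
Let $\II$ be a transverse ideal, and let $\eta>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $m(r,\lambda(\II))=S(r)$.
\item If the zero set of $\II$ has codimension at least two, then
\[N(r,\lambda(\II)^+)\le\eta T_h(r)+S(r).\]
\item If $\II$ is radical, then $N\bigl(r,(\lambda(\II)-1)^+\bigr)\le\eta T_h(r)+S(r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\II^{(j)}=\OO_V$. Applying Lemma~\ref{lem:derivative} $j$ times gives (i), and also
$\lambda_z(\II)\le j+\gamma_z$. Hence
$\lambda_z(\II)^+\le j\min(1,\lambda_z(\II)^+)+\gamma_z$, and (ii) follows from
Lemma~\ref{lem:codim}.

Let $\II$ be radical, and suppose that $\II'$ vanishes on a prime divisor. In the local
ring of that divisor, $\II$ is the maximal ideal, and it is preserved by $\delta$. This
contradicts transversality. So (ii) applies to $\II'$. By Lemma~\ref{lem:derivative},
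$(\lambda_z(\II)-1)^+\le\lambda_z(\II')^++\gamma_z$, which proves (iii).
\end{proof}

\section{From vector fields to the Second Main Theorem}\label{sec:proof}

We now prove \eqref{eq:goal}. The constructions in Steps 1--3 are algebraic and do not
involve $\eta$.

\medskip
\noindent\textbf{Step 1: Separating the invariant and transverse parts.}
The point $x$ defines a finite subscheme of $X_K$, hence a rational map from $V_0$ to
the Hilbert scheme of points of $X$. Let $\mathfrak b$ be its base ideal. Let
$B_0\subsetneq V_0$ be a closed subset with the following property: $V_0\setminus B_0$ is
smooth, and over it the normalized closure of $(y,x)$ in $V_0\times X$ is finite,
\'etale and disjoint from the inverse image of $D$. Put
\[
 \mathfrak a\coloneqq\mathfrak b\cdot\II_{B_0}.
\]
The increasing sequence $\mathfrak a^{(j)}$ stabilizes at an ideal $\JJ$ preserved by
$\delta$. Let $V$ be the normalized blow-up of $\JJ$, and write $\JJ\OO_V=\OO_V(-F)$. By
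Lemma~\ref{lem:blowup}, $\delta$ is regular on $V$ and preserves $\OO_V(-F)$.

Write $\mathfrak a\OO_V=\OO_V(-F)\cdot\mathfrak c$. A local equation $t$ of $F$ satisfies
$\delta t\in t\OO_V$, so $\mathfrak a^{(j)}\OO_V=\OO_V(-F)\cdot\mathfrak c^{(j)}$ for all $j$. Thus
$\mathfrak c$ is transverse. Let $W$ be its zero set. Then $\II_W$ is transverse as well.

Let $V'$ be the normalized closure of $(y,x)$ in $V\times X$, with projections
$\rho\colon V'\to V$ and $\pi\colon V'\to X$. It has function field $L$. Put
$\Delta\coloneqq\pi^{-1}(D)_{\mathrm{red}}$. On $V\setminus W$ the ideal $\mathfrak a$ is
invertible, hence so is its factor $\mathfrak b$, and the map to the Hilbert scheme is a
morphism. Therefore:
\begin{equation}\label{eq:model}
\begin{gathered}
 \rho\text{ is finite over }V\setminus W;\\
 \rho\text{ is \'etale and }\Delta\text{ is empty over }V\setminus(W\cup F).
\end{gathered}
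\end{equation}

\medskip
\noindent\textbf{Step 2: A rational section of $-(K_X+D)$.}
Work on the open subset of $V'$ where $V'$ and $\Delta$ are smooth over $k$. Its
complement has codimension at least two. There we have a locally split exact sequence
\[
 0\to\OO_{V'}\otimes_k\Omega_{k/\C}\to\Omega_{V'/\C}(\log\Delta)\to\Omega_{V'/k}(\log\Delta)\to0 .
\]
It induces a filtration of $\bigwedge^n\Omega_{V'/\C}(\log\Delta)$ with locally free
quotients $\bigwedge^{n-q}\Omega_{k/\C}\otimes_k\Omega^q_{V'/k}(\log\Delta)$.

Since $x$ is generic over $\C$, the pull-back map from $\pi^*\OO_X(K_X+D)$ to
$\bigwedge^n\Omega_{V'/\C}(\log\Delta)$ is nonzero. Take the smallest term of the filtration
containing its image, pass to the corresponding quotient, and apply a suitable linear
form on $\bigwedge^{n-q}\Omega_{k/\C}$. This gives a nonzero homomorphism
\[
 \sigma\colon\pi^*\OO_X(K_X+D)\longrightarrow\Omega^q_{V'/k}(\log\Delta)
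\]
for some $q$ with $0\le q\le n$.

Apply Proposition~\ref{prop:fields} to $\JJ$. The elements of $\mathfrak g$ extend uniquely to
$L$ and span $\Der_k(L)$. So there are $\theta_1,\dots,\theta_q\in\mathfrak g$ such that the
contraction
\[
 \psi\coloneqq\sigma(\,\cdot\,)(\theta_1,\dots,\theta_q)
\]
is a nonzero rational section of $\pi^*\OO_X(-K_X-D)$. By Lemma~\ref{lem:blowup}, the
$\theta_i$ are regular on $V$ and preserve $\OO_V(-F)$.

\medskip
\noindent\textbf{Step 3: Locating the poles.}
Let $E$ be a prime divisor of $V'$. We distinguish four cases.

(1) \emph{$\rho(E)\not\subset W\cup F$.} By \eqref{eq:model}, both $\sigma$ and the $\theta_i$
are regular along $E$. There is no pole.

(2) \emph{$\rho(E)\subset F$ and $\rho(E)\not\subset W$.} By \eqref{eq:model}, $\rho(E)$ is a
component of $F$. Let $t$ be a uniformizer of its local ring. A local equation of $F$ is a
unit times a positive power of $t$, so $\theta_it/t$ is regular. Let $u_2,\dots,u_d$ be
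elements of this local ring that lift a transcendence basis of the residue field. In
characteristic zero, $dt/t,du_2,\dots,du_d$ is a basis of the logarithmic differentials
along $E$ too. So the $\theta_i$ are logarithmic vector fields along $E$, and again there
is no pole.

(3) \emph{$\rho(E)$ is a divisor contained in $W$, and $\II_W$ has order one along $E$.} Then
$\rho$ is \'etale at the generic point of $E$, and the $\theta_i$ are regular there. Thus
$\psi$ has at most a simple pole along $E$, and none unless $E\subset\Delta$.

(4) \emph{$\rho(E)\subset W$, and either $\rho(E)$ has codimension at least two, or $\II_W$ has
order at least two along $E$.}

Let $E_1$ be the union of the divisors of type (3) contained in $\Delta$, and $E_2$ the
union of those of type (4). Both unions are finite. As $V'$ is normal, there is an
integer $c\ge1$ such that
\begin{equation}\label{eq:poles}
 \mathcal P\cdot\psi\ \text{ is regular, where }\ \mathcal P\coloneqq\II_{E_1}\II_{E_2}^{\,c}.
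\end{equation}

Consider the ideal quotient $(\II_{E_2}^2:\II_W\OO_{V'})$. Its zero set lies in $E_2$ and
contains no component of $E_2$ that maps onto a divisor. The image $W_2\subset W$ of this
zero set thus has codimension at least two in $V$. For some integer $c'$,
\begin{equation}\label{eq:square}
 \II_W\II_{W_2}^{\,c'}\,\OO_{V'}\subset\II_{E_2}^2 .
\end{equation}

\medskip
\noindent\textbf{Step 4: Bounding the characteristic by the poles.}
Write $\OO_X(K_X+D)=A_1\otimes A_2^{-1}$, with very ample bundles whose spaces of sections
have bases $(\alpha_i)$ and $(\beta_j)$. Choose $\LL,s_\nu,t_l$ for the ideal $\mathcal P$. By
\eqref{eq:poles}, the $t_l\psi\alpha_i$ are regular sections of $\LL\otimes\pi^*A_2$, and this
bundle is generated by the $s_\nu\beta_j$. Lemma~\ref{lem:weil}(i) gives
\[
 \log\Bigl|\frac{\psi\alpha_0}{\beta_0}\Bigr|+\log\max_i\Bigl|\frac{\alpha_i}{\alpha_0}\Bigr|
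 -\log\max_j\Bigl|\frac{\beta_j}{\beta_0}\Bigr|\le\lambda(\mathcal P)+\gamma .
\]
Apply $T(r,\cdot)$. The first term contributes $O(1)$, and the next two contribute
$T_f(r,A_1)-T_f(r,A_2)+O(1)$. Hence
\begin{equation}\label{eq:height}
 T_f(r,K_X+D)\le T(r,\lambda(E_1))+c\,T(r,\lambda(E_2))+S(r).
\end{equation}

\medskip
\noindent\textbf{Step 5: Counting the poles.}
Both $\II_{E_1}$ and $\II_{E_2}$ contain $\II_W\OO_{V'}$. By
Proposition~\ref{prop:transverse}(i), the proximity terms in \eqref{eq:height} are $S(r)$.

The ideal $\II_{E_1}$ also contains the inverse image of $\OO_X(-D)$. At a finite place,
therefore,
\begin{align*}
 \lambda_z(E_1)&\le\min\bigl(\ord_zf^*D,\ \lambda_z(W)\bigr)+\gamma_z\\
 &\le\min(1,\ord_zf^*D)+(\lambda_z(W)-1)^++\gamma_z .
\end{align*}
By \eqref{eq:square}, $2\lambda_z(E_2)\le\lambda_z(W)+c'\lambda_z(W_2)+\gamma_z$. The integer
$\lambda_z(E_2)$ is either nonpositive or at most $2\lambda_z(E_2)-1$. In both cases
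\[
 \lambda_z(E_2)\le(\lambda_z(W)-1)^++c'\lambda_z(W_2)^++\gamma_z .
\]
Apply Proposition~\ref{prop:transverse}(iii) to $\II_W$, and
Proposition~\ref{prop:transverse}(ii) to $\II_{W_2}\supset\II_W$. For any $\eta>0$,
\eqref{eq:height} becomes
\[
 T_f(r,K_X+D)\le N^{[1]}(r,f^*D)+(1+c+cc')\,\eta T_h(r)+S(r).
\]
Since $c$ and $c'$ do not depend on $\eta$, this proves \eqref{eq:goal} and
Theorem~\ref{thm:main}. \qed

\section{Geometric consequences}\label{sec:consequences}

Let $X^\circ\subset X$ be a dense open set on which $p$ is a morphism with finite fibers. We
always include $X\setminus X^\circ$ and $D$ in $Z$. For curves meeting $X^\circ$ we have
$T_{p\circ f}(r)\le cT_f(r)+O(1)$, with $c$ independent of $f$. For $e\ge1$, put
\begin{gather*}
 Y_e\coloneqq\Pj\bigl((\C^{N+1})^e\bigr),\\
 \Gamma_e\coloneqq\bigl\{(x,[U_0:\dots:U_{e-1}])\in X^\circ\times Y_e:\ U_0\ne0,\ p(x)=[U_0]\bigr\}.
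\end{gather*}
The fibers of $\Gamma_e\to Y_e$ are finite. For the $\xi_i$ we take the vector fields
induced by the elementary matrices.

\subsection{Proof of Theorem~\ref{thm:linear}}
Type (c) is a special case of type (b). Indeed, for nonconstant $\phi_j$, the function
$g_j\circ\phi_j$ satisfies a monic linear equation of the same order as $g_j$, whose
coefficients are rational expressions in $\phi_j$ and its derivatives. These are small,
because $T(r,\phi_j)=o(T(r,g_j\circ\phi_j))$ by Clunie's theorem \cite{Clunie1970}.

In cases (a) and (b), let $U$ be the given vector of functions representing $p\circ f$.
After division by leading coefficients and differentiation, each component satisfies a
monic equation of order exactly $e$ with small coefficients. So
\[
 h\coloneqq[U:U':\dots:U^{(e-1)}]
\]
solves a Lie system on $Y_e$ with small coefficients, and $(f,h)$ lies in $\Gamma_e$ outside
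a discrete set.

In case (a) the components of $U$ have finite order, and the lemma on the logarithmic
derivative gives $T_h(r)\le T_{p\circ f}(r)+O(\log r)$. In case (b) the affine coordinates
of $h$ are derivatives of the $u_j$ of order less than $e$. In both cases
$T_h(r)\le c_1T_f(r)+O(\log r)\ \parallel$, with $c_1$ independent of $f$. Apply
Theorem~\ref{thm:main} with $\varepsilon/(2c_1)$ in place of $\varepsilon$. \qed

\subsection{Proof of Theorem~\ref{thm:wronskian} for entire curves}\label{sec:wronskian}
Represent $p\circ f$ by a vector $U$ of meromorphic functions, one of which is $1$. Choose a
basis $v_1,\dots,v_e$ of their span from among them, so that $e\le N+1$. Let $w_j$ be the
Wronskian of $v_1,\dots,v_j$, with $w_0\coloneqq1$, and let $b_j$ be the logarithmic
derivative of $w_j/w_{j-1}$. With $\partial=d/dz$, the monic operator of order $e$
annihilating the span has the classical factorization
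\[
 \Lambda=(\partial-b_e)\cdots(\partial-b_1).
\]
Put $b\coloneqq w_e'/(e\,w_e)$ and $\nabla\coloneqq\partial-b$, and write
\[
 \Lambda=\nabla^e-\sum_{j<e}Q_j\nabla^j .
\]

If $U$ is multiplied by a meromorphic function, then $\Lambda$ and $\nabla$ are both
conjugated by that function, and the $Q_j$ do not change. Computing with a reduced
representation shows that the $Q_j$ are holomorphic wherever $W_f\ne0$. The factorization
shows that $Q_j$ is a differential polynomial of weight $e-j$ in the functions $b_i-b$.
These are linear combinations of logarithmic derivatives of the $w_i$. So $Q_j$ has poles
of order at most $e$, and the lemma on the logarithmic derivative gives
\[
 T(r,Q_j)\le e\,N^{[1]}(r,W_f)+O(\log^+T_f(r)+\log r)\qquad\parallel .
\]

Set $h\coloneqq[U:\nabla U:\dots:\nabla^{e-1}U]$. We have
$(\nabla^jU)'=\nabla^{j+1}U+b\nabla^jU$, and the scalar term $b$ acts trivially on $Y_e$. Thus
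$h$ solves a Lie system whose coefficients are among $0$, $1$ and the $Q_j$. The coordinates
of $h$ are fixed rational expressions in $U$ and its derivatives, so
$T_h(r)\le c_1T_f(r)+O(\log r)\ \parallel$, with $c_1$ independent of $f$. Apply
Theorem~\ref{thm:main} to each of the finitely many $\Gamma_e$. \qed

\subsection{Proof of Theorem~\ref{thm:wronskian} for compact curves}
Choose a nonconstant function $\tau$ on $B$ of degree at most $g+1$, and use the derivation
$d/d\tau$ in place of $d/dz$. The function $\kappa_z\coloneqq|\ord_zd\tau|$ satisfies
$\sum_z\kappa_z\le6g+2$. We claim that, with $Z$ and $C$ independent of $B$ and $\tau$,
admissible triples on $B$ with $f(B)\not\subset Z$ satisfy
\begin{equation}\label{eq:compact}
 \deg f^*(K_X+D)\le\#f^{-1}(D)+\varepsilon\deg h+C\Bigl(\sum_i\deg a_i+g+1\Bigr),
\end{equation}
where $\deg h$ refers to the ample bundle on $Y$.

Run the induction of Section~\ref{sec:reduction} on the triples over all $(B,\tau)$ at once.
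The places are the points of $B$, and there are no infinite places. Replace $T(r,\lambda)$ by
$\sum_z\lambda_z$, and Jensen's formula by the fact that a principal divisor has degree zero.
Add a multiple of $\kappa$ to the error functions, and let $S$ stand for a quantity bounded by
a uniform multiple of $\sum_i\deg a_i+g+1$.

Properties of differentiation on the source were used in three places.
\begin{itemize}
\item The estimates \eqref{eq:sizes} now follow from $\deg(du/d\tau)\le2\deg u+\sum_z\kappa_z$.
\item In Lemma~\ref{lem:derivative}, the function $u^{-1}du/d\tau$ has a pole of order at most
$1+\kappa_z$ at $z$.
\item In Lemma~\ref{lem:codim}, we also exclude the points with $\kappa_z>0$. At the other
points $\tau$ is a local coordinate.
\end{itemize}
The rest of the proof is unchanged and gives \eqref{eq:compact}.

Now construct $Q_j$ and $h$ as in Section~\ref{sec:wronskian}. The function $Q_j$ is regular
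away from the inflection points and the support of $\kappa$, and its pole at $z$ has order at
most $e(1+\kappa_z)$. So $\deg Q_j\le e(\iota(f)+12g+4)$. Likewise
$\deg h\le c_1(\deg f^*A+g+1)$. The assertion follows from \eqref{eq:compact}. \qed

\subsection{Proof of Theorem~\ref{thm:general-type}}
Since $K_X+D$ is big, $m(K_X+D)-A$ is linearly equivalent to an effective divisor for some $m$.
Add this divisor to $Z$. Then $T_f(r)\le mT_f(r,K_X+D)+O(1)$, and similarly for degrees. The two
inequalities follow from Theorem~\ref{thm:wronskian} with $\varepsilon=1/(2m)$.

A Zariski dense curve in $X\setminus D$ of one of the types in Theorem~\ref{thm:linear} would
satisfy $T_f(r)=O(\log r)\ \parallel$ for the same reason. Such a curve is rational, and it is
not Zariski dense when $n\ge2$. \qed

\subsection{Examples and the role of $\varepsilon$}
Let $D\subset\Pj^n$ be a simple normal crossing divisor of degree $d$. For a Zariski dense curve
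of one of the types in Theorem~\ref{thm:linear}, we obtain Griffiths' inequality in its truncated
form,
\[
 (d-n-1-\varepsilon)\,T_f(r,\OO(1))\le N^{[1]}(r,f^*D)+O(\log r)\qquad\parallel .
\]
By Theorem~\ref{thm:wronskian}, the same holds for Zariski dense curves with
$N^{[1]}(r,W_f)=o(T_f(r))$. This covers every Zariski dense curve given by a fundamental system of a
monic linear equation with entire coefficients, however fast they grow, since its Wronskian has no
zeros.

The Fermat quintic, which motivated \cite{WangXie2026}, has no holomorphic projective connection.
Theorem~\ref{thm:general-type} nevertheless applies to it. Suppose that $u^d+v^d+w^d=1$ in
meromorphic functions, with $d\ge5$, and that $u^d$ and $v^d$ satisfy monic linear differential
equations with small coefficients. Taking $p=[1:u^d:v^d]$ shows that $u$ and $v$ are algebraically
dependent.

\begin{remark}
As in the semi-abelian case \cite{NWY2008}, the term $\varepsilon T_f(r)$ cannot be dropped. Let $X$
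be the blow-up of $\Pj^1\times\Pj^1$ at $(1,1)$, with exceptional curve $E$, and let $D$ be the toric
boundary, so that $K_X+D\sim E$. The Zariski dense curve $f(z)=(e^{2\pi iz},e^{2\pi iz^2})$ is of type
(a) for the Segre embedding of $\Pj^1\times\Pj^1$. It omits $D$ and meets $E$ at every integer. Hence
$T_f(r,K_X+D)\ge2r-o(r)$, while $N^{[1]}(r,f^*D)=0$.
\end{remark}

\end{document}
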